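\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{quest}[equation]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cen}{cen}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Isom}{Isom}

\title{Area Rigidity of a Single Surface in Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed hyperbolic 3-manifold contains a closed surface whose least area, among all metrics with sectional curvature at most $-1$, is maximized by the hyperbolic metric and by no other. This was known for well-distributed totally geodesic surfaces, which need not exist. We prove it for every minimal surface that is nearly geodesic and nearly equidistributed, in any dimension $n\geq 3$, and with a linear stability estimate. We also show that a closed hyperbolic manifold of dimension at least three is determined exactly, among manifolds with sectional curvature at most $-1$, by the lengths of finitely many closed geodesics.
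\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g_0)$ be a closed hyperbolic 3-manifold and let $\Sigma$ be a closed $\pi_1$-injective surface in $M$. For a metric $g$ on $M$, write $\Area_g(\Sigma)$ for the least area of a map homotopic to $\Sigma$. When $g$ has sectional curvature at most $-1$, the Gauss--Bonnet formula on a least area representative gives
\begin{equation}\label{gb}
\Area_g(\Sigma)\leq 2\pi|\chi(\Sigma)|.
\end{equation}
If $\Sigma$ is totally geodesic, then $g_0$ attains this bound. Lowe \cite{Lowe} asked whether $g_0$ is then the only maximizer. He showed that if $M$ contains infinitely many closed totally geodesic surfaces, the answer is yes for all but finitely many of them, and he gave examples of surfaces for which it is no.

His hypothesis forces $M$ to be arithmetic \cite{BFMS,MM}, and many hyperbolic 3-manifolds contain no closed totally geodesic surface at all. For a surface that is not totally geodesic, (\ref{gb}) is strict at $g_0$. It then gives no reason for $g_0$ to maximize area, even locally. Our first result is that the phenomenon nevertheless occurs in every closed hyperbolic 3-manifold.

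\begin{thm}\label{three}
Every closed hyperbolic 3-manifold $(M,g_0)$ contains a closed connected immersed $\pi_1$-injective surface $\Sigma$ such that
\[
\Area_g(\Sigma)\leq \Area_{g_0}(\Sigma)
\]
for every metric $g$ with sectional curvature at most $-1$, with equality only if $g$ is isometric to $g_0$.
\end{thm}

We prove a more precise statement in all dimensions. For the rest of the paper, $(M,g_0)=\Gamma\backslash\HH^n$ is a closed hyperbolic manifold with $n\geq3$.

A closed connected immersed minimal surface $\Sigma$ in $M$ is \emph{$\eps$-distributed} if its second fundamental form has norm at most $\eps$, and its normalized area measure on the Grassmann bundle $Gr_2(M)$ is within $\eps$ of the uniform measure. Distances between probability measures are Wasserstein distances $W_1$.

A \emph{$\Gamma$-space} is a complete simply connected manifold $(X,g_X)$, of any finite dimension, with sectional curvature at most $-1$ and with an isometric action of $\Gamma$. The action need not be discrete or faithful. We call $X$ \emph{standard} if there is an equivariant distance preserving map $\HH^n\to X$. We write $\Area_X(\Sigma)$ for the infimum of the areas, over a fundamental domain, of $\pi_1(\Sigma)$-equivariant Lipschitz maps $\tilde\Sigma\to X$. The main example is the universal cover of a closed manifold $N$ homotopy equivalent to $M$ with curvature at most $-1$. It is standard exactly when the homotopy equivalence is homotopic to an isometry.

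\begin{thm}\label{main}
There are $\eps,C>0$, depending only on $M$, with the following property. Let $\Sigma$ be an $\eps$-distributed surface, let $X$ be a $\Gamma$-space, and put
\[
D=1-\frac{\Area_X(\Sigma)}{\Area_{g_0}(\Sigma)}.
\]
\begin{enumerate}
\item We have $D\geq0$, and $D=0$ if and only if $X$ is standard.
\item If $D\leq\eps$, there is an equivariant harmonic map $f:\HH^n\to X$ with
\[
f^*g_X\leq(1+CD)\,g_0\qquad\text{and}\qquad \|f^*g_X-g_0\|_{L^1(M)}\leq CD.
\]
\end{enumerate}
\end{thm}

No lower curvature bound or diameter bound is assumed. For $n=3$ the theorem contains \cite[Theorem 1.5]{Lowe}, because distinct totally geodesic surfaces equidistribute \cite{MS}.

\begin{rem}
For $n=3$, $\eps$-distributed surfaces exist for every $\eps>0$ (Section \ref{surfaces}), so Theorem \ref{three} follows from Theorem \ref{main}. If moreover $M$ has no closed totally geodesic surface, then every $K$-quasi-Fuchsian surface with $K$ close enough to $1$ qualifies. For $n\geq4$, surface subgroups are constructed in \cite{H15,KR}, but we do not address whether they can be chosen to be $\eps$-distributed. The next theorem requires no such input.
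\end{rem}

Write $\ell_X(\gamma)$ for the translation length of $\gamma\in\Gamma$ on $X$, and $\ell_0(\gamma)$ for its translation length on $\HH^n$.

\begin{thm}\label{lengths}
There is a finite set $F\subset\Gamma$ such that every $\Gamma$-space $X$ with $\ell_X(\gamma)\geq\ell_0(\gamma)$ for all $\gamma\in F$ is standard.
\end{thm}

Both theorems rest on the following estimate. It says that the metrics with curvature at most $-1$ form a set with a corner at $g_0$. Here and below, $c$ and $C$ denote positive constants that may change from line to line.

\begin{thm}\label{local}
There are $\eps_0,c,C>0$, depending only on $M$, with the following property. Let $f:\HH^n\to X$ be an equivariant harmonic map to a $\Gamma$-space. Put $h=f^*g_X-g_0$ and $\delta=\|h\|_{L^1(M)}$, and suppose $\delta\leq\eps_0$. Then $h\leq C\delta g_0$, and
\[
\int_{SM}h(v,v)\,d\nu(v)\leq -c\,\delta
\]
for every probability measure $\nu$ on the unit tangent bundle $SM$ within $\eps_0$ of the Liouville measure. If $\delta=0$, then $X$ is standard.
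\end{thm}

Near $g_0$, therefore, one nearly equidistributed closed geodesic is as good as one surface. Globally it is not, as we show in Section \ref{examples}. Some assumption on the distribution of $\Sigma$ is needed in Theorem \ref{main}, by \cite[Theorem 6.1]{Lowe}, but we do not know the best one.

\begin{quest}
Does Theorem \ref{main} hold if the tangent planes of $\Sigma$ are only assumed to be $\eps$-dense in $Gr_2(M)$? Does it have an analogue for complex hyperbolic manifolds and nearly totally real surfaces?
\end{quest}

\subsection{Related Work}

Calegari--Marques--Neves \cite{CMN} proved that, among metrics with curvature at most $-1$ on a closed hyperbolic 3-manifold, their minimal surface entropy is minimized only by the hyperbolic metric. Jiang \cite{J} studied this in higher dimensions. Alvarez--Lowe--Smith \cite{ALS1,ALS2} proved rigidity of the marked area and energy spectra of $k$-surfaces under one-sided curvature bounds; see also \cite{ALLS} for the problem with boundary. The rigidity arguments for closed manifolds fix a metric and then run through infinitely many surfaces. In Theorem \ref{main} one surface is fixed first, and it works for all metrics. To our knowledge the only earlier result of this kind under an upper curvature bound is Lowe's. His proof glues totally geodesic cubes into $\HH^n$, and it has no counterpart for surfaces that are not totally geodesic.

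With $F$ replaced by all of $\Gamma$, Theorem \ref{lengths} follows from the entropy rigidity theorems of Hamenst\"adt \cite{H90} and Bourdon \cite{B}. Butt \cite{Bu} and Cantrell--Reyes \cite{CR} showed that finitely many lengths determine the marked length spectrum approximately. The point of Theorem \ref{lengths} is that the conclusion is exact.

Deroin--Tholozan \cite{DT} used harmonic maps to dominate actions of surface groups on spaces of curvature at most $-1$. The trace of the Bochner inequality that we use goes back to Eells--Sampson; see \cite{F} for CAT($-1$) targets. We keep the whole tensor inequality and combine it with Koiso's estimate for the Einstein operator \cite{Ko}.

Foertsch--Schroeder \cite{FS1,FS2} proved the Ptolemy inequality at infinity in CAT($-1$) spaces, and characterized spheres among compact Ptolemy spaces. Section \ref{ptolemy} is a variant of the second result with no compactness or continuity, in the spirit of Carath\'eodory's theorem on circle preserving maps. The use there of three pairwise crossing geodesics is related to an example in \cite{FS1}.

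\subsection{Outline}

The proof of Theorem \ref{main} has a local part and a global part.

The local part is Theorem \ref{local}, proved in Section \ref{localproof}. The tensor $h$ solves a linear elliptic equation whose source is nonnegative up to quadratic terms. The total mass of the source controls $h$, and it also forces $h$ to be negative on average.

The global part, in Sections \ref{ptolemy} and \ref{global}, shows that $X$ is close to $\HH^n$ when $D$ is small. A random triangulation of $\Sigma$ shows that most large planar quadrilaterals of $\HH^n$ correspond to quadrilaterals in $X$ that are hard to fill. Such quadrilaterals nearly satisfy Ptolemy's equality. In the limit we obtain a map on $S^{n-1}$ that satisfies this equality on every circle. We classify these maps, and exclude the degenerate ones using the invariance of Haar measure.

Section \ref{lengthproof} proves Theorem \ref{lengths}, and Section \ref{examples} gives the examples.

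\section{Background}\label{background}

Put $G=\Isom(\HH^n)$, fix a point $o$ in a plane $\HH^2\subset\HH^n$, and let $\PP$ be the Haar probability measure on $\Gamma\backslash G$. Circles and balls in $S^{n-1}=\partial\HH^n$ are always round.

\subsection{}\label{cat}

Let $Y$ be a complete CAT($-1$) space, with Gromov product $(x|y)_p=\frac12(d(p,x)+d(p,y)-d(x,y))$. By \cite{NS},
\begin{equation}\label{ns}
e^{-(x|z)_p}\leq e^{-(x|y)_p}+e^{-(y|z)_p}.
\end{equation}
The Bourdon metric on $\partial Y$ is $d_p(\xi,\xi')=e^{-(\xi|\xi')_p}$. It equals $1$ exactly when $p$ lies on the geodesic $\xi\xi'$. In $\HH^2$ it is the sine of half the angle at $p$. Let $b_\xi$ be the Busemann function that vanishes at $p$ and decreases toward $\xi$. Then
\begin{equation}\label{change}
d_z(\xi,\xi')^2=d_p(\xi,\xi')^2\,e^{-b_\xi(z)-b_{\xi'}(z)}.
\end{equation}

\begin{thm}[{\cite[Theorem 1.1]{FS1}}]\label{fs}
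Distinct points $\xi_1,\dots,\xi_4\in\partial Y$ satisfy
\[
d_p(\xi_1,\xi_3)d_p(\xi_2,\xi_4)\leq d_p(\xi_1,\xi_2)d_p(\xi_3,\xi_4)+d_p(\xi_1,\xi_4)d_p(\xi_2,\xi_3).
\]
Equality holds if and only if their convex hull is isometric to an ideal quadrilateral in $\HH^2$ with diagonals $\xi_1\xi_3$ and $\xi_2\xi_4$.
\end{thm}

Let $A(x,y,z)<\pi$ denote the area of the comparison triangle in $\HH^2$. By Reshetnyak's majorization theorem \cite{R}, the geodesic triangle $xyz$ bounds a Lipschitz disc of area at most $A(x,y,z)$.

\subsection{}\label{surfaces}

Let $\Sigma$ be a closed minimal surface in $M$ whose second fundamental form has norm less than $1$. As in \cite{U}, it is $\pi_1$-injective, and the normal exponential map of $\tilde\Sigma$ is a diffeomorphism onto $\HH^n$. At distance $r$, in a normal direction with principal curvatures $\pm\lambda$, the projection to $\tilde\Sigma$ multiplies areas by at most $(\cosh^2r-\lambda^2\sinh^2r)^{-1}\leq1$. So the area of $\Sigma$ is $\Area_{g_0}(\Sigma)$.

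Now let $n=3$, and pass to the orientable double cover if necessary. Building on Kahn--Markovi\'c \cite{KM}, Al Assal \cite[Theorem 1.1]{A} determined the limit measures of connected $K_k$-quasi-Fuchsian minimal surfaces with $K_k\to1$. They are exactly the convex combinations of the uniform measure and the measures on closed totally geodesic surfaces. The second fundamental forms of such surfaces tend uniformly to zero \cite{Se}. Hence $\eps$-distributed surfaces exist for every $\eps>0$.

\subsection{}\label{harmonic}

If $\Gamma$ fixes no point of $\partial X$, there is a smooth equivariant harmonic map $\HH^n\to X$, and it minimizes energy among equivariant Lipschitz maps \cite{La,KS}.

We say that $\Gamma$-spaces $X_k$ \emph{converge to} $\HH^n$ if there are equivariant Borel maps $j_k:\HH^n\to X_k$ such that, for each $L$, $d(j_kx,j_ky)-d(x,y)\to0$ uniformly on $\{d(x,y)\leq L\}$.

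\begin{lem}\label{conv}
If $X_k$ converges to $\HH^n$, then for large $k$ there are equivariant harmonic maps $f_k:\HH^n\to X_k$, and $\|f_k^*g_{X_k}-g_0\|_{L^1(M)}\to0$.
\end{lem}

\begin{proof}
Fix a large $L$, and take points $x_i$ at spacing $L$ along any geodesic. Consecutive points $j_kx_i$ are at distance $L+o(1)$, and $(j_kx_{i-1}|j_kx_{i+1})_{j_kx_i}=o(1)$. By the local-to-global principle for broken geodesics, for large $k$,
\[
d(j_kx_0,j_kx_N)\geq N(L-C_0)\quad\text{for all }N,
\]
where $C_0$ is absolute. So $j_k$ is a quasi-isometric embedding, $\Gamma$ fixes no point of $\partial X_k$, and $f_k$ exists. As $f_k$ is at bounded distance from $j_k$, the mean of $|df_k(v)|$ along every geodesic ray is asymptotically at least $1-C_0/L$. Thus the Liouville mean of $|df_k(v)|$ is at least $1-o(1)$.

For an upper bound fix $r\in(0,1)$. Let $\mu_x$ be the normalized volume on $B(x,r)$, and let $J_k(x)$ be the barycenter of $(j_k)_*\mu_x$. The barycenter is $1$-Lipschitz for $W_1$ \cite{St}. If $d(x,x')=t\leq r$, a transvection shows that $W_1(\mu_x,\mu_{x'})\leq t\cosh r$. Some optimal coupling leaves the common mass of $\mu_x$ and $\mu_{x'}$ fixed, and so moves mass at most $Ct/r$. Therefore $d(J_kx,J_kx')\leq t\cosh r+o(1)\,t/r$. Since $r$ is arbitrary and $f_k$ minimizes energy, the Liouville mean of $|df_k(v)|^2$ is at most $1+o(1)$.

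The two bounds give $|df_k(v)|\to1$ in $L^2(SM)$, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{local}}\label{localproof}

All norms in this section are taken on $M$. Put $T=f^*g_X=g_0+h$, and let $\Delta=-\nabla^*\nabla$.

\subsection{}

For an orthonormal frame $e_i$, the Bochner formula for a harmonic map reads
\[
\tfrac12(\Delta T)(v,v)=\sum_i|\nabla df(e_i,v)|^2-(n-1)T(v,v)-\sum_i\langle R^X(df\,v,df\,e_i)df\,e_i,df\,v\rangle .
\]
Since $X$ has curvature at most $-1$, the tensor
\[
P:=\tfrac12\Delta T+(n-1)T-(\tr T)T+T^2
\]
satisfies $P(v,v)\geq\sum_i|\nabla df(e_i,v)|^2\geq0$. In terms of $h$,
\begin{equation}\label{pde}
Lh:=\tfrac12\Delta h+h-(\tr h)g_0=P+Q,\qquad Q=(\tr h)h-h^2 .
\end{equation}
If $\delta=0$, then $P=0$. So $f$ is a totally geodesic isometric immersion and $X$ is standard.

The trace of $P\geq0$ gives $\Delta\tr T\geq-2(n-1)\tr T$. The mean value inequality then gives $\|h\|_\infty\leq C$. Hence $\|h\|_{2n}\leq C\delta^{1/2n}$, which is as small as we like if $\eps_0$ is small.

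The operator $L$ is invertible. On multiples of $g_0$ it acts as $\frac12\Delta-(n-1)$. On traceless tensors it acts as $\frac12\Delta+1$, and there Koiso's inequality $\int|\nabla h|^2\geq n\int|h|^2$ holds \cite{Ko}. As $n>2$, $L$ is negative definite. The kernel of $L^{-1}$ is bounded by $C\,d(x,y)^{2-n}$.

Finally, let $\beta(Z)=\dv Z-\frac12d\tr Z$. We have $\beta(h)=0$, because the stress-energy tensor of a harmonic map is divergence free. In terms of the Lichnerowicz Laplacian, $L=-\frac12\Delta_L-(n-1)$. On an Einstein manifold $\beta$ intertwines $\Delta_L$ with the Hodge Laplacian. Therefore
\begin{equation}\label{bianchi}
\beta(P+Q)=0 .
\end{equation}

\subsection{}

Put $m=\int\tr P$ and $B=m+\|h\|_{2n}^2$, and fix $r_0$ less than half the injectivity radius of $M$. We claim that
\begin{equation}\label{morrey}
\int_{B(x,\rho)}\tr P\leq CB\rho^{n-2}\qquad\text{for all }x\in M,\ \rho\leq r_0 .
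\end{equation}
The proof follows the usual monotonicity formula. Let $r$ be the distance from $x$, and let $V=\eta(r)\sinh r\,\partial_r$. Here $\eta=(\sinh\max(r,\rho))^{2-n}$ for $r\leq r_0$, and $\eta$ is cut off between $r_0$ and $2r_0$. By (\ref{bianchi}), $\int\langle P+Q,\Psi\rangle=0$, where
\[
\Psi=\tfrac12(\dv V)g_0-\nabla V=\Big(\frac{n-2}{2}\,\eta\cosh r+\frac12\eta'\sinh r\Big)g_0-\eta'\sinh r\,dr^2 .
\]
For $r<\rho$ we have $\Psi\geq c\rho^{2-n}g_0$. For $\rho<r<r_0$ the coefficient of $g_0$ vanishes, so $\Psi\geq0$. Everywhere $|\Psi|\leq Cr^{2-n}$. Since $P\geq0$,
\[
c\rho^{2-n}\int_{B(x,\rho)}\tr P\leq Cm+C\int|Q|\,r^{2-n}\leq Cm+C\|Q\|_n\leq CB ,
\]
which is (\ref{morrey}).

Let $\rho_j=2^{-j}r_0$ and $p_j(x)=\int_{B(x,\rho_j)}\tr P$. Then $\|p_j\|_\infty\leq CB\rho_j^{n-2}$ and $\|p_j\|_1\leq CB\rho_j^n$, so $\|p_j\|_{2n}\leq CB\rho_j^{n-2+1/n}$. Since $|L^{-1}P|\leq Cm+C\sum_j\rho_j^{2-n}p_j$, we get $\|L^{-1}P\|_{2n}\leq CB$. Also $\|L^{-1}Q\|_\infty\leq C\|Q\|_n\leq CB$. Thus $\|h\|_{2n}\leq Cm+C\|h\|_{2n}^2$. For small $\eps_0$ this gives $\|h\|_{2n}\leq Cm$.

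Integrating the trace of (\ref{pde}) gives $-(n-1)\int\tr h=m+\int\tr Q$. For small $\eps_0$ we have $|\int\tr Q|\leq C\|h\|_{2n}\,m\leq m/2$. So $m$, $\delta$, $\|h\|_{2n}$ and $-\int\tr h$ are all comparable. In particular,
\begin{equation}\label{avg}
\|h\|_{2n}\leq C\delta,\qquad\int\tr h\leq-c\delta .
\end{equation}

\subsection{}

By (\ref{pde}) and the bound on $\|h\|_\infty$, we have $\Delta h\geq-C|h|g_0$. The heat semigroup $e^{t\Delta}$ preserves the order on symmetric tensors. On functions it maps $L^{2n}$ to $L^\infty$ with norm at most $Ct^{-1/4}$ for $t\leq1$. Hence
\[
h=e^{t\Delta}h-\int_0^te^{s\Delta}(\Delta h)\,ds\leq e^{t\Delta}h+Ct^{3/4}\delta\,g_0 .
\]
The tensor $e^{t\Delta}h$ has $C^1$ norm at most $C_t\delta$. Taking $t=1$ gives $h\leq C\delta g_0$. Its trace has the same integral as $\tr h$, so (\ref{avg}) gives
\[
\int h(v,v)\,d\nu\leq\big(-c+C_t\eps_0+Ct^{3/4}\big)\delta .
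\]
Choosing first $t$ and then $\eps_0$ small proves Theorem \ref{local}. \qed

\section{Maps That Satisfy Ptolemy's Equality}\label{ptolemy}

Let $Y$ be a complete CAT($-1$) space with base point $p$, and let $\phi:S^{n-1}\to\partial Y$ be any map. Write $|ab|=d_p(\phi(a),\phi(b))$. We call $\phi$ \emph{Ptolemaic} if
\[
|ac||be|=|ab||ce|+|ae||bc|
\]
whenever $a,b,c,e$ are distinct points in this cyclic order on a circle. No continuity or measurability is assumed.

\begin{prop}\label{class}
Let $\phi$ be Ptolemaic.
\begin{enumerate}
\item If $\phi$ is not injective, then at most two of its fibers contain more than one point, and $\phi$ takes at most four values on each circle.
\item If $\phi$ is injective, then it is the boundary map of a unique distance preserving map $\iota:\HH^n\to Y$.
\end{enumerate}
\end{prop}

\subsection{}

Call $A\subset S^m$ \emph{circularly convex} if no circle contains points $a,b,c,e$ in cyclic order with $a,c\in A$ and $b,e\notin A$. The complement of such a set is also circularly convex.

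\begin{lem}\label{round}
Let $m\geq2$ and let $A\subset S^m$ be circularly convex. Suppose $A$ and its complement each contain at least two points. Then $A$ lies between an open ball and its closure.
\end{lem}

\begin{proof}
If any point outside $A$ is sent to infinity, $A$ becomes a convex subset of $\RR^m$. Suppose it has empty interior. Then it lies in a hyperplane, and a circle through two points of $A$ and a point off the hyperplane violates circular convexity. So $A$ has interior, and so does its complement.

Send an interior point of the complement to infinity, and let $B$ be the smallest closed ball containing $A$. Then $\bar A$ meets $\partial B$ in two distinct points $u,v$. Suppose some interior point of $B$ is not in $A$, and send that point to infinity. Now $A$ is convex and misses an open ball whose boundary contains $u$ and $v$. This is impossible, since $[u,v]\subset\bar A$.
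\end{proof}

\subsection{}

We prove part (1). If $a,b,c,e$ are in cyclic order and $\phi(a)=\phi(c)$, Ptolemy's equality gives $|ab||ae|=0$. So every fiber is circularly convex.

Let $A$ be a fiber with at least two points. If its complement has at most one point, we are done. Otherwise $A$ lies between an open ball and its closure. Let $B$ be the complementary open ball, fix $a\in A$, and put $\rho(x,y)=|xy|/(|xa||ya|)$ for $x,y\in B$. If $z,x,y\in B$ and some point of $A$ lie in this order on a circle, then
\begin{equation}\label{add}
\rho(z,y)=\rho(z,x)+\rho(x,y).
\end{equation}

We claim that $\rho\equiv0$. Regard $B$ as a conformal model of $\HH^{n-1}$, with Busemann functions $B_\xi$ for $\xi\in\partial B$. Suppose $B_\xi(x)<B_\xi(y)$. Sending $\xi$ to infinity, we see that the circle through $\xi,x,y$ passes in order through $\xi$, $x$, $y$ and the interior of $A$. So (\ref{add}) holds for all $z\in B$ near $\xi$. Applying this to three pairs, we find that
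\[
B_\xi(x)<B_\xi(y)<B_\xi(w)\quad\Longrightarrow\quad\rho(x,w)=\rho(x,y)+\rho(y,w).
\]
Given $y\neq w$ in $B$, choose $\xi_0$ on the boundary of their bisector, and choose $x$ with $B_{\xi_0}(x)<B_{\xi_0}(y)=B_{\xi_0}(w)$. Moving $\xi_0$ slightly to either side of the bisector gives
\[
\rho(x,w)=\rho(x,y)+\rho(y,w)\quad\text{and}\quad\rho(x,y)=\rho(x,w)+\rho(w,y).
\]
So $\rho(y,w)=0$, as claimed.

Thus $\phi$ takes two distinct constant values $\phi(a)$ and $\phi(a')$ on the two components of $S^{n-1}\setminus\partial B$. By Lemma \ref{round}, any fiber with two points has interior, so it is the fiber over one of these values.

It remains to show that a circle cannot contain three points $z_1,z_2,z_3$ with other values. Such a circle lies in $\partial B$. Take $z_4$ on it so that $z_1,\dots,z_4$ are in cyclic order, and put $\alpha_i=|z_ia|$ and $\beta_i=|z_ia'|$. The circle through $z_i$ and $z_j$ orthogonal to $\partial B$ gives $|z_iz_j||aa'|=\alpha_i\beta_j+\alpha_j\beta_i$. Substituting in Ptolemy's equality for $z_1,\dots,z_4$ gives
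\[
\alpha_1\alpha_3\beta_2\beta_4+\alpha_2\alpha_4\beta_1\beta_3=0 .
\]
Hence $\alpha_4=\beta_4=0$, which contradicts $\phi(a)\neq\phi(a')$.

\subsection{}

We turn to part (2). Write $\widehat{ac}$ for the geodesic in $Y$ from $\phi(a)$ to $\phi(c)$. By Theorem \ref{fs}, if the geodesics $ac$ and $be$ cross in $\HH^n$, then $\widehat{ac}$ and $\widehat{be}$ cross at a single point. Also, the images of any three distinct points span an ideal hyperbolic triangle.

For $a\in S^{n-1}$ and $z\in Y$, define functions on $S^{n-1}$ by
\[
q_a(e)=|ae|^2,\qquad w_z(e)=\exp b_{\phi(e)}(z).
\]
Let $z\in\widehat{ac}$. In a hyperbolic triangle we have $d_z(\phi a,\phi e)^2+d_z(\phi c,\phi e)^2=1$. With (\ref{change}) this gives
\begin{equation}\label{linear}
w_z=\frac{q_a}{w_z(a)}+\frac{q_c}{w_z(c)},\qquad w_z(a)w_z(c)=|ac|^2 .
\end{equation}
Any three of the functions $q_a$ are linearly independent, as one sees by evaluating them at the same three points. Applying (\ref{linear}) at a crossing point shows that four of them are dependent when the points are concyclic. So for every circle $C$, the functions $q_a$ with $a\in C$ span a three dimensional space $W_C$.

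\begin{lem}\label{concur}
Suppose the geodesics $ac$, $be$, $b'e'$ pass through one point of $\HH^n$ and are not coplanar. Then $\widehat{be}$ and $\widehat{b'e'}$ cross $\widehat{ac}$ at the same point.
\end{lem}

\begin{proof}
Let $C$ be the circle through $b,e,b',e'$, so that $a\notin C$. Suppose the crossing points $z,z'$ are distinct. By (\ref{linear}), $w_z$ and $w_{z'}$ lie in $W_C$ and have the same span as $q_a$ and $q_c$. So $q_a\in W_C$.

Let $S$ be the 2-sphere containing $C$ and $a$. Every $u\in S\setminus C$ lies on a circle through $a$ that meets $C$ twice. Hence $q_u\in W_C$ for all $u\in S$. The determinant of $(|u_iu_j|^2)$ therefore vanishes for any four points of $S$. This determinant factors as in Heron's formula, so one of the three products $|u_iu_j||u_ku_l|$ is the sum of the other two.

Fix $u_0\in S$. In the metric $|uv|/(|uu_0||vu_0|)$ on $S\setminus\{u_0\}$, every triangle is then degenerate. By Menger's theorem \cite{Me}, a metric space with this property and at least five points embeds isometrically in $\RR$. We obtain an injection $\pi:S\to\RR\cup\{\infty\}$ that carries the cross-ratios of $|\cdot|$ to the usual ones. By Ptolemy's equality, $\pi$ takes pairs that separate each other on a circle to pairs that separate each other. So preimages of intervals are circularly convex.

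Divide $\RR\cup\{\infty\}$ into three intervals, each containing at least two values of $\pi$. By Lemma \ref{round}, $S$ is covered by three closed round discs with disjoint nonempty interiors. This is impossible.
\end{proof}

Since $n\geq3$, the lemma also holds for three distinct coplanar geodesics through a point: compare with a fourth geodesic transverse to their plane. So for each $x\in\HH^n$, the geodesics $\widehat{ac}$ with $x\in ac$ have a unique common point. We call it $\iota(x)$.

To see that $\iota$ preserves distances, use the upper half space model with an arbitrary point of $S^{n-1}$ as $\infty$. Put $\rho(a,b)=|ab|/(|a\infty||b\infty|)$ on $\RR^{n-1}$. This metric is additive along lines. Let $v$ be a unit vector, and let $b=a+sv$ and $e=a-tv$ with $s,t>0$. The geodesics $a\infty$ and $be$ cross at $(a,\sqrt{st})$. Let $z$ be the image of this point under $\iota$. Opposite angles at $z$ in the ideal quadrilateral are equal, so
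\[
d_z(\phi a,\phi b)\,d_z(\phi a,\phi e)=d_z(\phi\infty,\phi e)\,d_z(\phi\infty,\phi b).
\]
By (\ref{change}) and (\ref{linear}), this says that
\begin{equation}\label{power}
\rho(a,a+sv)\,\rho(a,a-tv)=w_{\iota(a,\sqrt{st})}(\infty)^{-2}=:\kappa_a(st).
\end{equation}
It follows that $\kappa_a(st)\kappa_a(1)=\kappa_a(s)\kappa_a(t)$. Since $\kappa_a$ is increasing, $\rho(a,a+sv)=\rho(a,a+v)s^{\alpha(a)}$ for some $\alpha(a)>0$. For $s>1$, additivity gives
\[
\rho(a,a+v)(s^{\alpha(a)}-1)=\rho(a+v,a+2v)(s-1)^{\alpha(a+v)} .
\]
Letting $s\to1$ shows that $\alpha\equiv1$. So on each line $\rho$ is a constant multiple of Euclidean distance. By (\ref{power}), the constant is the same for all lines through a point, and hence for all lines.

Now (\ref{power}) says that $b_{\phi(\infty)}(\iota(a,y))+\log y$ is constant. So $\iota$ maps the geodesic $a\infty$ isometrically onto $\widehat{a\infty}$. As $\infty$ was arbitrary, $\iota$ preserves distances and has boundary map $\phi$. It is unique because every point of $\HH^n$ is the intersection of two geodesics. This proves Proposition \ref{class}. \qed

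\section{Proof of Theorem \ref{main}}\label{global}

Most of this section is devoted to the following statement.

\begin{prop}\label{stab}
Let $\Sigma_k$ be $\eps_k$-distributed with $\eps_k\to0$, and let $X_k$ be $\Gamma$-spaces with $\Area_{X_k}(\Sigma_k)\geq(1-o(1))\Area_{g_0}(\Sigma_k)$. Then $X_k$ converges to $\HH^n$.
\end{prop}

\subsection{}

We begin with the quadrilaterals that are hard to fill.

\begin{defn}
A quadruple $(y_1,y_2,y_3,y_4)$ in a $\Gamma$-space $X$ is \emph{$\theta$-full} if, with indices mod $4$,
\[
\sum_iA(m,y_i,y_{i+1})\geq2\pi-\theta\quad\text{for all }m\in X.
\]
\end{defn}

By Section \ref{cat}, a geodesic quadrilateral that is not $\theta$-full bounds a disc of area less than $2\pi-\theta$. Put $t_{ij}=e^{d(y_i,y_j)/2}$.

\begin{lem}\label{full}
As $\theta\to0$, uniformly over $X$ and over $\theta$-full quadruples, we have $(y_i|y_j)_{y_l}\to\infty$ for distinct $i,j,l$, and
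\[
\frac{t_{12}t_{34}+t_{14}t_{23}}{t_{13}t_{24}}\to1 .
\]
\end{lem}

\begin{proof}
Taking $m=y_1$ and $m=y_2$ shows that each of the four triangles $y_iy_jy_l$ has comparison area at least $\pi-\theta$. The comparison triangles therefore converge to ideal triangles, which gives the first claim.

Let $m$ minimize $\sum_id(m,y_i)$, and put $r_i=d(m,y_i)$. Let $s$ be the least of the products $(y_i|y_j)_{y_1}$ with $i,j\neq1$. By thinness of triangles, moving distance $s$ from $y_1$ toward $y_2$ decreases the sum of the four distances by at least $2s-C$. Moving from $y_1$ to $m$ decreases it by at most $2r_1$. So $r_1\to\infty$, and likewise $r_i\to\infty$ for all $i$.

In particular the unit vectors $v_i$ at $m$ pointing to the $y_i$ are defined, and $\sum v_i=0$. The numbers $a_{ij}=\sin^2\frac12\angle(v_i,v_j)$ therefore satisfy
\[
a_{12}=a_{34},\quad a_{13}=a_{24},\quad a_{14}=a_{23},\quad a_{12}+a_{13}+a_{14}=2 .
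\]
Let $\alpha_{ij}\geq\angle(v_i,v_j)$ be the comparison angles at $m$, and put $s_{ij}=\sin\frac12\alpha_{ij}$. Fullness gives $\sum_i\alpha_{i,i+1}\leq2\pi+\theta$. Hence
\[
1\leq2-a_{13}\leq s_{12}s_{34}+s_{14}s_{23}\leq\sin^2\frac{\alpha_{12}+\alpha_{34}}4+\sin^2\frac{\alpha_{14}+\alpha_{23}}4\leq1+\theta .
\]
It follows that $1-\theta\leq a_{13}\leq s_{13}s_{24}\leq1$. Since $r_i\to\infty$, the law of cosines gives $t_{ij}e^{-(r_i+r_j)/2}=s_{ij}+o(1)$. The second claim follows.
\end{proof}

\subsection{}

We will use quadrilaterals that are not full to save area. Every vertex in a triangulation costs $2\pi$, so we need many disjoint quadrilaterals with comparatively few vertices.

A \emph{frame} on a hyperbolic surface $S=\Lambda\backslash\HH^2$ is an element $u\in\Lambda\backslash\Isom(\HH^2)$. We normalize Haar measure on frames to have total mass $\Area(S)$. Fix four distinct directions at $o\in\HH^2$ in cyclic order, and real numbers $r_1,\dots,r_4$. Let $x_i=x_i(R)$ be the point at distance $R+r_i$ in the $i$th direction.

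\begin{lem}\label{pack}
Given $\kappa,\theta>0$ and $\eta\in(0,1)$, the following holds for all large $R$. Let $S$ be a closed hyperbolic surface. Let $U$ be a set of frames with $|U|\geq\kappa\Area(S)$, such that the injectivity radius at $uo$ exceeds $20R$ for $u\in U$. Then there are a finite set $\Pi\subset S$ and a family $\mathcal F$ of embedded convex geodesic quadrilaterals with vertices in $\Pi$ such that:
\begin{enumerate}
\item the quadrilaterals meet only at common vertices, and contain no points of $\Pi$ other than their own vertices;
\item each has vertices $z_i\in B(ux_i,\eta)$ for some $u\in U$;
\item $\theta\,\#\mathcal F-2\pi\,\#\Pi\geq R^{-4}\Area(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Pi$ be a Poisson process on $S$ of intensity $\lambda=R^{-4}$. Let $a$ be the area of a ball of radius $\eta$, and define $\tau$ by $\tau(\lambda a)^4=R^{-3}$. For each $z\in\Pi^4$, take an independent Poisson process of intensity $\tau$ on the set of $u\in U$ with $z_i\in B(ux_i,\eta)$ for all $i$. Call the resulting pairs $(u,z)$ \emph{candidates}. For large $R$, each candidate spans an embedded convex quadrilateral whose sides pass within $C$ of $uo$. Constants here may depend on the fixed data, but not on $R$ or $S$.

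We compute expectations by the Mecke formula \cite{LP}. The expected number of candidates is $R^{-3}|U|$. A quadrilateral has area less than $2\pi$, so the expected number of candidates containing a further point of $\Pi$ is at most $2\pi\lambda R^{-3}|U|$.

Next we count pairs of candidates $(u,z),(u',z')$ whose quadrilaterals meet at a point that is not a common vertex. By the injectivity radius assumption, such a pair lies in an embedded ball.

Suppose first that they have no common vertex. Each quadrilateral is covered by $CR$ unit balls in a fixed position relative to its frame. Given $u$, the frame $u'$ therefore lies in a set of measure at most $CR^2$. The expected number of such pairs is at most $CR^2\cdot R^{-6}|U|$.

Suppose next that they have a common vertex $z_i=z'_j$. Seen from this vertex, each quadrilateral lies within angle $Ce^{-R}$ of the direction to $uo$, respectively $u'o$. The two sectors meet, so $d(uo,u'o)\leq C$. Once $u'o$ is given, the condition $u'x_j\in B(ux_i,2\eta)$ confines $u'$ to an angle $Ce^{-R}$. So, given $u$, the frame $u'$ lies in a set of measure at most $Ce^{-R}$. The two candidates involve at least four distinct points of $\Pi$, and $\lambda a\leq1$. The expected number of such pairs is thus at most
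\[
Ce^{-R}\tau^2(\lambda a)^4|U|\leq CR^{10}e^{-R}|U| .
\]

All three error terms are $o(R^{-3})|U|$. Discard every candidate involved in one of them, and let $\mathcal F$ consist of the rest. The expectation of $\theta\#\mathcal F-2\pi\#\Pi$ is then at least $(\frac12\theta\kappa R^{-3}-2\pi R^{-4})\Area(S)$. This exceeds $R^{-4}\Area(S)$ for large $R$.
\end{proof}

\subsection{}

Now let $\Sigma_k$ and $X_k$ be as in Proposition \ref{stab}. Tile $\HH^n$ by the translates of a Dirichlet domain for $\Gamma$. Choose any equivariant Borel map $y_k:\HH^n\to X_k$ that is constant on the interior of each tile. For a unit speed ray $x$ in $\HH^n$ and $g\in G$, write
\[
y(g,x)=y_k(g\,x(R)),
\]
suppressing $k$ and $R$ from the notation. An \emph{event} is a family of Borel sets $E(k,R)\subset\Gamma\backslash G$, and we put
\[
\PP^*(E)=\limsup_{R\to\infty}\ \limsup_{k\to\infty}\ \PP(E(k,R)).
\]

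\begin{prop}\label{most}
Let $x_1,\dots,x_4$ be rays whose endpoints are distinct and in cyclic order on a circle, and let $\theta>0$. Let $E$ be the event that $(y(g,x_1),\dots,y(g,x_4))$ is not $\theta$-full. Then $\PP^*(E)=0$.
\end{prop}

\begin{proof}
Suppose $\PP^*(E)>4\kappa>0$. By right invariance of $\PP$, we may assume that the circle is $\partial\HH^2$. Let $x_i'$ be the parametrized geodesic through $o$ with $d(x_i(t),x_i'(t))\to0$ as $t\to\infty$.

Each point $gx_i(R)$ is uniformly distributed in $M$. So there is $\eta\in(0,1)$, independent of $R$, such that outside a set of measure $\kappa$ all four points are farther than $4\eta$ from the walls of the tiling. Fix $R$ so large that Lemma \ref{pack} applies, that $d(x_i(R),x_i'(R))<\eta$, and that $\PP(E(k,R))>4\kappa$ for infinitely many $k$.

Whether $g\in E(k,R)$ depends only on the four tiles involved, and there are finitely many such quadruples of tiles up to $\Gamma$. After passing to a subsequence, we therefore have an open set $W$, independent of $k$, with $\PP(W)\geq3\kappa$ and the following property. If $g\in W$ and $p_i\in B(gx_i'(R),2\eta)$, then $(y_k(p_1),\dots,y_k(p_4))$ is not $\theta$-full. We may take $W$ to be invariant under the pointwise stabilizer $G_0$ of $\HH^2$.

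Give $\Sigma_k$ the hyperbolic metric conformal to the induced one, and let $F_k:\HH^2\to\HH^n$ lift the immersion. The induced curvature tends uniformly to $-1$. By the maximum principle and interior elliptic estimates, the conformal factor tends to $1$ in $C^1$. For a frame $u$, let $g_k(u)\in G/G_0$ be the isometric embedding of $\HH^2$ tangent to $F_k\circ u$ at $o$, up to scale. Then $F_k\circ u$ is $o(1)$-close to $g_k(u)$ on every fixed ball, uniformly in $u$. Moreover $g_k(u)$ equidistributes in $\Gamma\backslash G/G_0$.

The proportion of frames at which the injectivity radius is at most $20R$ tends to zero. Indeed, any limit of $g_k(u)$ along such frames is a plane preserved by a nontrivial element of $\Gamma$ that moves the base point by at most $40R$. Such a plane contains the axis of that element. Since $n\geq3$, these limits lie in a closed set of measure zero.

So for large $k$, Lemma \ref{pack} applies to the set $U$ of frames with $g_k(u)\in W$ and injectivity radius greater than $20R$. Each quadrilateral of $\mathcal F$ has vertices whose images under $y_k\circ F_k$ are not $\theta$-full.

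Extend the sides and one diagonal of each quadrilateral to a maximal system of disjoint, essential, pairwise non-isotopic arcs with endpoints in $\Pi$. These cut $\Sigma_k$ into $2\#\Pi+2|\chi(\Sigma_k)|$ triangles. Define an equivariant Lipschitz map $\tilde\Sigma_k\to X_k$ as follows. Map vertices by $y_k\circ F_k$ and edges to geodesics, ignoring the diagonals. Fill each quadrilateral of $\mathcal F$ with area less than $2\pi-\theta$, and each remaining triangle with area less than $\pi$. This gives
\[
\Area_{X_k}(\Sigma_k)\leq2\pi|\chi(\Sigma_k)|+2\pi\#\Pi-\theta\#\mathcal F\leq(1-R^{-4})\,2\pi|\chi(\Sigma_k)| .
\]
But $\Area_{g_0}(\Sigma_k)=(1+o(1))\,2\pi|\chi(\Sigma_k)|$ by Gauss--Bonnet, and $R$ is fixed. This contradicts our assumption on $X_k$.
\end{proof}

\subsection{}\label{limits}

We now explain how to extract Ptolemaic maps. For points of a $\Gamma$-space, let $\cen(y_1,y_2,y_3)$ be the point $q\in[y_1,y_2]$ with $(y_1|y_3)_q=(y_2|y_3)_q$. It lies within a universal distance of all three sides of the triangle.

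Choose a ray $x_\xi$ ending at $\xi$ for each $\xi\in S^{n-1}$. Suppose we are given events $E_\theta$ with $\PP^*(E_\theta)>0$ for all $\theta>0$. By Proposition \ref{most}, for every $\theta>0$ and every finite $F\subset S^{n-1}$ we can choose $k$, $R$ and $g\in E_\theta(k,R)$ with the following property: the points $y_\xi=y(g,x_\xi)$ make every cyclically ordered concyclic quadruple in $F$ into a $\theta$-full quadruple.

Take an ultrafilter on the pairs $(F,\theta)$ along which $F$ exhausts the sphere and $\theta\to0$. Choose distinct points $a,b,c\in S^{n-1}$, and let $(Y,p)$ be the ultralimit of the spaces $X_k$ based at $p=\cen(y_a,y_b,y_c)$. It is a complete CAT($-1$) space.

Every triple of distinct points extends to a concyclic quadruple, so the first claim of Lemma \ref{full} applies to it. Thus $d(p,y_\xi)\geq(y_a|y_b)_{y_\xi}\to\infty$ for $\xi\neq a,b$. Also $d(p,y_a)=(y_b|y_c)_{y_a}\to\infty$, and similarly for $b$. So the segments $[p,y_\xi]$ converge to a ray in $Y$. Call its endpoint $\phi(\xi)$.

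By (\ref{ns}), truncating two of these segments at distance $t$ changes $e^{-(y_\xi|y_{\xi'})_p}$ by at most $2e^{-t}$. Therefore
\begin{equation}\label{limit}
d_p(\phi(\xi),\phi(\xi'))=\lim e^{-(y_\xi|y_{\xi'})_p},
\end{equation}
and the same holds for any base points at bounded distance from $p$. By Lemma \ref{full}, $\phi$ is Ptolemaic. By the choice of $p$, the points $\phi(a),\phi(b),\phi(c)$ are distinct.

\subsection{}

Next we show that quadruples rarely degenerate.

\begin{lem}\label{tight}
For rays $x_1,\dots,x_4$ as in Proposition \ref{most}, let $r(g)=t_{14}t_{23}/(t_{13}t_{24})$, computed for the points $y(g,x_i)$. Then $\PP^*(r<\eta)\to0$ as $\eta\to0$.
\end{lem}

\begin{proof}
Suppose $\PP^*(r<\eta)\geq\kappa>0$ for all $\eta$, and fix $N>2/\kappa$. Choose disjoint arcs $I_1,\dots,I_N$ of one circle. Choose $s_j\in G$ so that the rays $s_jx_1,\dots,s_jx_4$ end at points $a_j,b_j,c_j,e_j$ lying in this order along $I_j$. Use these as the rays $x_\xi$ at these $4N$ points.

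Each function $r(gs_j)$ has the same distribution as $r(g)$. So the event $E_\theta$ that at least three of them are less than $\theta$ has $\PP^*(E_\theta)\geq\kappa-2/N>0$. Apply Section \ref{limits}. Along the ultrafilter the three indices are constant, say $1,2,3$. We take the base triple to be $b_1,b_2,b_3$.

By (\ref{limit}), $|a_je_j||b_jc_j|=0$ for $j=1,2,3$. Suppose $\phi(a_1)=\phi(e_1)$. Fibers are circularly convex, so this fiber contains either $b_1$ and $c_1$, or $b_2$ and $b_3$. The second is impossible. So in either case $\phi(b_1)=\phi(c_1)$, and likewise $\phi(b_j)=\phi(c_j)$ for $j=2,3$. We have found three distinct fibers with more than one point, which contradicts Proposition \ref{class}.
\end{proof}

After a cyclic relabeling, the lemma also applies to the ratio $t_{12}t_{34}/(t_{13}t_{24})$.

\subsection{}

Fix distinct $a,b,c\in S^{n-1}$ such that $o$ is the point of the geodesic $ab$ with $d_o(a,c)=d_o(b,c)$. Fix rays $x_a,x_b,x_c$ ending at them. Define an equivariant map $m=m_{k,R}:G\to X_k$ and its error by
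\begin{gather*}
m(g)=\cen\big(y(g,x_a),y(g,x_b),y(g,x_c)\big),\\
\err(g,g')=\big|d(m(g),m(g'))-d(go,g'o)\big| .
\end{gather*}

\begin{lem}\label{centers}
For almost every $s\in G$ and every $\eta>0$, we have $\PP^*(\err(g,gs)>\eta)=0$.
\end{lem}

\begin{proof}
For almost every $s$, the six points $a,b,c,sa,sb,sc$ are distinct. Use the rays $sx_a,sx_b,sx_c$ at the last three. Choose two further points $e,e'$ on the circle through $a,b,c$, with any rays.

Suppose the conclusion fails. By Lemma \ref{tight}, there is $\eta'>0$ for which the following event has positive $\PP^*$: we have $\err(g,gs)>\eta$, and both ratios of each quadruple in $\{a,b,c,e,e'\}$ are at least $\eta'$. Apply Section \ref{limits} to this event, with base triple $a,b,c$.

For each of these quadruples, the three products in Ptolemy's equality for $\phi$ are either all zero or all positive. The quadruples $\{a,b,c,e\}$ and $\{a,b,c,e'\}$ show that $\phi(e)$ and $\phi(e')$ differ from $\phi(a),\phi(b),\phi(c)$. The quadruple $\{a,b,e,e'\}$ then shows that $\phi(e)\neq\phi(e')$. So $\phi$ takes five values on a circle. By Proposition \ref{class} it is injective, and it is the boundary map of a distance preserving map $\iota:\HH^n\to Y$.

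Since $\phi(sa),\phi(sb),\phi(sc)$ are distinct, the points $m(gs)$ stay at bounded distance from $p$. By (\ref{limit}), their limit is the unique point $q$ on the geodesic $\phi(sa)\phi(sb)$ with $d_q(\phi(sa),\phi(sc))=d_q(\phi(sb),\phi(sc))$. That point is $\iota(so)$. In the same way $m(g)\to\iota(o)$. Hence $\err(g,gs)\to0$ along the ultrafilter, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stab}]
By Lemma \ref{centers} and Fatou's lemma, we can let $R=R_k\to\infty$ so slowly that $\err(g,gs)\to0$ in measure on $(\Gamma\backslash G)\times K$, for every compact $K\subset G$.

Fix $L$ and a small $\eta>0$. Let $V$ be a small neighborhood of the identity in $G$, with $d(o,vo)\leq\eta$ for $v\in V$. Call $g$ \emph{good} if $\err(g,gv)\leq\eta$ for at least half of the $v\in V$. The good set is $\Gamma$-invariant, and its measure in $\Gamma\backslash G$ tends to $1$.

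Let $g,g'$ be good with $d(go,g'o)\leq L$. The pairs $(gv,g'v')$ with $\err(g,gv)\leq\eta$ and $\err(g',g'v')\leq\eta$ have measure at least $|V|^2/4$. So for large $k$, independently of $g$ and $g'$, one of these pairs has $\err(gv,g'v')\leq\eta$. The triangle inequality then gives $\err(g,g')\leq7\eta$.

Divide a fundamental domain into finitely many Borel sets of diameter less than $\eta$. For large $k$, each of them lies in $B(go,2\eta)$ for some good $g$. Define $j_k$ to be $m(g)$ on that set, and extend equivariantly. Then $j_k$ distorts distances up to $L-4\eta$ by at most $11\eta$. Letting $L\to\infty$ and $\eta\to0$ slowly completes the proof.
\end{proof}

\subsection{}

We can now prove Theorem \ref{main}. Let $\nu$ be the normalized measure on the unit tangent bundle of $\Sigma$, viewed as a measure on $SM$. If $\eps$ is small, $\nu$ is within $\eps_0$ of the Liouville measure.

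By Proposition \ref{stab} and Lemma \ref{conv}, we may also choose $\eps$ so that, whenever $D\leq\eps$, there is an equivariant harmonic map $f$ with $\delta=\|h\|_{L^1}\leq\eps_0$. The Jacobian of $f$ on a 2-plane is at most the mean of $|df(v)|^2$ over the unit circle of that plane. Theorem \ref{local} therefore gives
\[
\Area_X(\Sigma)\leq\Big(1+\int h(v,v)\,d\nu\Big)\Area_{g_0}(\Sigma)\leq(1-c\delta)\Area_{g_0}(\Sigma).
\]
Thus $D\leq\eps$ implies $D\geq c\delta$. Together with Theorem \ref{local}, this proves (2), shows that $D\geq0$ always, and shows that $D=0$ forces $X$ to be standard. Conversely, if $X$ is standard, the nearest point projection to the invariant copy of $\HH^n$ shows that $D=0$. \qed

\section{Proof of Theorem \ref{lengths}}\label{lengthproof}

Suppose the theorem is false. Then there are nonstandard $\Gamma$-spaces $X_k$ such that each $\gamma\in\Gamma$ has $\ell_{X_k}(\gamma)\geq\ell_0(\gamma)$ for all large $k$. We will show that a subsequence converges to $\HH^n$.

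This suffices. By \cite{Si}, some $\gamma_0\in\Gamma$ has a closed geodesic whose normalized length measure is within $\eps_0$ of the Liouville measure. For large $k$, Lemma \ref{conv} and Theorem \ref{local} give
\[
\ell_{X_k}(\gamma_0)\leq(1-c\delta_k)^{1/2}\ell_0(\gamma_0)
\]
with $\delta_k>0$, which is a contradiction.

\subsection{}

Fix a finite generating set of $\Gamma$. Choose $o_k\in X_k$ minimizing, to within $1$, the largest displacement $\lambda_k$ of a generator. We first show that $\lambda_k$ is bounded, by the argument of Bestvina \cite{Be} and Paulin \cite{P}.

If it is not, an ultralimit of the spaces $\lambda_k^{-1}X_k$ is an $\RR$-tree on which $\Gamma$ acts with no global fixed point. Suppose $\alpha$ and $\beta$ fix an arc of this tree. Then they move the endpoints of a segment in $X_k$ of length $L_k\to\infty$ by $o(L_k)$. By CAT($-1$) comparison, they act on the middle third of the segment as translations, up to an error $o(1)$. So $\ell_{X_k}([\alpha,\beta])\to0$, and our hypothesis forces $[\alpha,\beta]=1$.

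Arc stabilizers are therefore abelian, and hence cyclic. A torsion free hyperbolic group with such an action splits over a cyclic or trivial subgroup, by Rips' theorem \cite[Theorem 9.5]{BF}. The fundamental group of a closed aspherical manifold of dimension at least three has no such splitting.

\subsection{}

So $\Gamma$ acts on the ultralimit $(Y,p)$ of $(X_k,o_k)$, and $d(p,\gamma p)\geq\ell_0(\gamma)$ for all $\gamma$. That $Y$ contains an invariant copy of $\HH^n$ is essentially the rigidity theorem of Hamenst\"adt and Bourdon \cite{H90,B}. We give the short argument, since $Y$ need not be proper.

There is a finite subset of $\Gamma$ such that every $\gamma$ satisfies $\ell_0(\gamma\gamma')\geq d(o,\gamma o)-C$ for some $\gamma'$ in the subset. Hence $d(p,\gamma p)\geq d(o,\gamma o)-C$, and the orbit map is a quasi-isometric embedding. By the Morse lemma, its boundary map $\phi:S^{n-1}\to\partial Y$ satisfies $(\phi a|\phi b)_p\geq(a|b)_o-C$. So $\phi$ is injective, equivariant and Lipschitz.

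Work in a chart $\RR^{n-1}$. By Kirchheim's theorem \cite{Ki}, for almost every $x$ there is a seminorm with
\[
t^{-1}d_p\big(\phi(x+tu),\phi(x+tv)\big)\to\|u-v\|\quad\text{as }t\to0 .
\]
As $\phi$ is not constant, we can choose $x$ so that the seminorm is nonzero. By cocompactness there are $t_j\to0$ and $\gamma_j\in\Gamma$ such that the maps $u\mapsto\gamma_j(x+t_ju)$ converge to some $s\in G$. Cross-ratios are $\Gamma$-invariant, so $\phi\circ s$ has the same cross-ratios as $\|\cdot\|$. Since $\phi$ is injective, $\|\cdot\|$ is a norm. It satisfies Ptolemy's inequality by Theorem \ref{fs}, so it is Euclidean by Schoenberg's theorem \cite{Sc}.

Thus $\phi\circ s\circ A$ preserves cross-ratios for some invertible linear map $A$. The homeomorphism $s\circ A$ then conjugates $\Gamma$ to a cocompact lattice in $G$, so it is M\"obius by Mostow rigidity. It follows that $\phi$ preserves cross-ratios, and in particular is Ptolemaic.

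Proposition \ref{class} gives a distance preserving map $\iota:\HH^n\to Y$, which is equivariant by uniqueness. Approximating $\iota$ on finer and finer finite subsets of a fundamental domain gives maps $j_k$ as in Section \ref{harmonic}, along a subsequence. This proves Theorem \ref{lengths}. \qed

\section{Examples Where Rigidity Fails}\label{examples}

The inequality of Theorem \ref{main} is false for an equidistributed closed geodesic. This follows from a variant of the warped products used in \cite[Section 6]{Lowe}, where they are credited to Lima and Mazet. Manifolds as in the next proposition exist in every dimension \cite{Mi}.

\begin{prop}
Suppose $M$ contains an embedded two-sided closed totally geodesic hypersurface $S$. For every $L>0$ there is a metric on $M$ with sectional curvature at most $-1$ in which the following holds. If a closed geodesic of $g_0$ crosses $S$ transversely, then every loop freely homotopic to it has length at least $2L$.
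\end{prop}

\begin{proof}
Let $S\times[-w,w]$ be an embedded collar. Choose $\lambda\geq\cosh w$ with $\lambda\tanh w>2$. In the metric $\lambda^{-2}g_0$, the collar is $dt^2+\lambda^{-2}\cosh^2(\lambda t)g_S$ with $|t|\leq w/\lambda$.

Let $\psi$ be a smooth even function with $1\leq\psi\leq\lambda$, equal to $1$ on $[-L,L]$ and to $\lambda$ for $|t|\geq L+\tau$. Let $F$ be a positive even solution of $F''=\psi^2F$. If $\tau$ is small, then $F'/F<2$ at $L+\tau$. So $F'/F=\lambda\tanh w$ at some $t_1>L+\tau$. Scale $F$ so that $F(t_1)=\lambda^{-1}\cosh w\leq1$. Near $t_1$ we then have $F(t)=\lambda^{-1}\cosh(w-\lambda(t_1-t))$.

We may therefore replace the collar by $S\times[-t_1,t_1]$ with the metric $dt^2+F^2g_S$. Its sectional curvatures lie between $-\psi^2$ and $-(1+F'^2)/F^2$. Both are at most $-1$, since $F\leq1$. A loop as in the statement must run from one end of the new collar to the other.
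\end{proof}

Every closed geodesic that is close enough to equidistributed crosses $S$. So the local maximum for its length given by Theorem \ref{local} is not a global one, and its length is in fact unbounded. In the same degenerating metrics, Theorem \ref{main} shows that the area of an $\eps$-distributed surface stays below its hyperbolic value.

\begin{thebibliography}{ALLS}

\bibitem[A]{A} F. Al Assal, \emph{Limits of asymptotically Fuchsian surfaces in a closed hyperbolic 3-manifold}, arXiv:2309.02164.

\bibitem[ALLS]{ALLS} S. Alvarez, T. Lefeuvre, B. Lowe and G. Smith, \emph{Foliated Plateau problems, surface Radon transforms, and boundary area rigidity in dimension three}, arXiv:2609.29470.

\bibitem[ALS1]{ALS1} S. Alvarez, B. Lowe and G. Smith, \emph{Foliated Plateau problems and asymptotic counting of surface subgroups}, arXiv:2212.13604.

\bibitem[ALS2]{ALS2} S. Alvarez, B. Lowe and G. Smith, \emph{Rigidity of the hyperbolic marked energy spectrum and entropy for $k$-surfaces}, arXiv:2412.14389.

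\bibitem[BFMS]{BFMS} U. Bader, D. Fisher, N. Miller and M. Stover, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021).

\bibitem[Be]{Be} M. Bestvina, \emph{Degenerations of the hyperbolic space}, Duke Math. J. 56 (1988).

\bibitem[BF]{BF} M. Bestvina and M. Feighn, \emph{Stable actions of groups on real trees}, Invent. Math. 121 (1995).

\bibitem[Bo]{B} M. Bourdon, \emph{Sur le birapport au bord des CAT($-1$)-espaces}, Publ. Math. IH\'ES 83 (1996).

\bibitem[Bu]{Bu} K. Butt, \emph{Approximate control of the marked length spectrum by short geodesics}, arXiv:2210.15101.

\bibitem[CMN]{CMN} D. Calegari, F. C. Marques and A. Neves, \emph{Counting minimal surfaces in negatively curved 3-manifolds}, Duke Math. J. 171 (2022).

\bibitem[CR]{CR} S. Cantrell and E. Reyes, \emph{Approximate marked length spectrum rigidity in coarse geometry}, arXiv:2410.01965.

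\bibitem[DT]{DT} B. Deroin and N. Tholozan, \emph{Dominating surface group representations by Fuchsian ones}, Int. Math. Res. Not. (2016).

\bibitem[FS1]{FS1} T. Foertsch and V. Schroeder, \emph{Hyperbolicity, CAT($-1$)-spaces and the Ptolemy inequality}, Math. Ann. 350 (2011).

\bibitem[FS2]{FS2} T. Foertsch and V. Schroeder, \emph{A M\"obius characterization of metric spheres}, arXiv:1008.3250.

\bibitem[F]{F} B. Freidin, \emph{A Bochner formula for harmonic maps into non-positively curved metric spaces}, arXiv:1605.08461.

\bibitem[H1]{H90} U. Hamenst\"adt, \emph{Entropy-rigidity of locally symmetric spaces of negative curvature}, Ann. of Math. 131 (1990).

\bibitem[H2]{H15} U. Hamenst\"adt, \emph{Incompressible surfaces in rank one locally symmetric spaces}, Geom. Funct. Anal. 25 (2015).

\bibitem[J]{J} R. Jiang, \emph{Counting essential minimal surfaces in closed negatively curved $n$-manifolds}, arXiv:2108.01796.

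\bibitem[KM]{KM} J. Kahn and V. Markovi\'c, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem[KR]{KR} J. Kahn and Z. Rao, \emph{Surface subgroups for cocompact lattices of isometries of $\HH^{2n}$}.

\bibitem[Ki]{Ki} B. Kirchheim, \emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994).

\bibitem[Ko]{Ko} N. Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978).

\bibitem[KS]{KS} N. Korevaar and R. Schoen, \emph{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. 5 (1997).

\bibitem[La]{La} F. Labourie, \emph{Existence d'applications harmoniques tordues \`a valeurs dans les vari\'et\'es \`a courbure n\'egative}, Proc. Amer. Math. Soc. 111 (1991).

\bibitem[LP]{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge Univ. Press, 2017.

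\bibitem[Lo]{Lowe} B. Lowe, \emph{Rigidity of totally geodesic hypersurfaces in negative curvature}, arXiv:2306.01254.

\bibitem[MM]{MM} G. Margulis and A. Mohammadi, \emph{Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[Me]{Me} K. Menger, \emph{Untersuchungen \"uber allgemeine Metrik}, Math. Ann. 100 (1928).

\bibitem[Mi]{Mi} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

\bibitem[MS]{MS} S. Mozes and N. Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[NS]{NS} B. Nica and J. \v{S}pakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. 10 (2016).

\bibitem[P]{P} F. Paulin, \emph{Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels}, Invent. Math. 94 (1988).

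\bibitem[R]{R} Yu. G. Reshetnyak, \emph{Non-expansive maps in a space of curvature no greater than $K$}, Sibirsk. Mat. Zh. 9 (1968).

\bibitem[Sc]{Sc} I. J. Schoenberg, \emph{A remark on M. M. Day's characterization of inner-product spaces and a conjecture of L. M. Blumenthal}, Proc. Amer. Math. Soc. 3 (1952).

\bibitem[Se]{Se} A. Seppi, \emph{Minimal discs in hyperbolic space bounded by a quasicircle at infinity}, Comment. Math. Helv. 91 (2016).

\bibitem[Si]{Si} K. Sigmund, \emph{On the space of invariant measures for hyperbolic flows}, Amer. J. Math. 94 (1972).

\bibitem[St]{St} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).

\bibitem[U]{U} K. Uhlenbeck, \emph{Closed minimal surfaces in hyperbolic 3-manifolds}, Ann. of Math. Stud. 103 (1983).

\end{thebibliography}

\end{document}
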